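\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Oh}{\mathcal{O}}

\title{Annealing One Window at a Time:\\ The Error Tolerance of Submodular Minimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how well a submodular function on $n$ elements can be minimized when each of its values carries an arbitrary fixed error of size at most $\rho$. Known methods lose $\Oh(n\rho)$. We give a polynomial-time algorithm that loses $\Oh(n^{2/3}\rho)$, and we prove that every algorithm with polynomially many queries loses $\Omega(n^{2/3}\rho/\log n)$. This determines the error tolerance up to one logarithmic factor. The algorithm anneals the Lov\'asz extension past the temperature at which the Gibbs measure is guaranteed to be approximately log-concave. It resamples one short window of the chain of level sets at a time, and on each window the Hit-and-Run sampler of Belloni, Liang, Narayanan and Rakhlin still applies.

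The same Gibbs measure is useful when the errors are random. We show that bandit submodular minimization has minimax regret $\Oh^*(n^{5/4}\sqrt T)$, and that $T$ noisy evaluations suffice for optimization error $\Oh^*(n^{5/4}/\sqrt T)$. The previous exponent was $3/2$ in both problems. These two bounds are information-theoretic, and we do not prove that they are tight.
\end{abstract}

\section{Introduction and Problem Formulation}

Let $V=\{1,\dots,n\}$. A function $f:2^V\to\R$ is submodular if $f(S\cup U)+f(S\cap U)\le f(S)+f(U)$ for all $S,U\subseteq V$. Suppose that we can only evaluate a function $F:2^V\to\R$ with
\begin{equation}\label{eq:model}
\max_{S\subseteq V}|F(S)-f(S)|\le\rho .
\end{equation}
The function $F$ is fixed before the algorithm starts and is otherwise arbitrary, so repeating a query does not help. The algorithm knows $\rho>0$ and a bound $M\ge\rho$ on $\max F-\min F$. It must return a set $\widehat S$ with
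\begin{equation}\label{eq:goal}
f(\widehat S)-\min f\le\epsilon .
\end{equation}
How small can $\epsilon/\rho$ be if only polynomially many queries are allowed?

Treating the Lov\'asz extension as an approximately convex function gives $\epsilon=\Oh(n\rho)$. A modular function with hidden random signs shows that about $\sqrt n\rho$ is unavoidable. To our knowledge, nothing was known between these bounds. We show that the correct exponent is $2/3$.
\begin{itemize}
\item A polynomial-time randomized algorithm achieves \eqref{eq:goal} with $\epsilon=\Oh(n^{2/3}\rho)$ (Corollary~\ref{cor:main}).
\item Any randomized algorithm with polynomially many queries has $\epsilon=\Omega(n^{2/3}\rho/\log n)$, whatever its running time (Theorem~\ref{thm:lower}).
\end{itemize}

Our starting point is the idea of Belloni, Liang, Narayanan and Rakhlin \cite{BLNR}: a Gibbs measure can be sampled as long as its potential is within a constant of a convex function, whatever local minima the error creates. Applied to the whole Lov\'asz extension, this allows inverse temperature $1/\rho$. However, the extension is an integral over a threshold $t\in[0,1]$, and a move confined to a window of length $1/K$ sees only a $1/K$ share of the error. Such moves can be sampled at inverse temperature $K/\rho$. We prove that, for submodular functions, they keep making progress as long as $K\lesssim n^{1/3}$.

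Section~\ref{sec:bandit} turns to zero-mean noise and to bandit feedback. Throughout, $\Oh^*$ suppresses powers of logarithms of the parameters, and $C,c$ denote positive absolute constants.

\section{Prior Work}

With exact values, submodular minimization is solvable in polynomial time \cite{GLS}. Blais et al.\ \cite{BCELR} needed a version for approximate values in tolerant junta testing, and obtained one for polynomially small errors. El Halabi and Jegelka \cite{EJ} showed that the subgradient method tolerates errors of order $\epsilon/n$. The same tolerance follows from \cite{BLNR}. For general convex functions at high accuracy, $\epsilon/n$ is essentially optimal \cite{RL}; see also \cite{SV}. An improvement must therefore use more than convexity. Horel and Singer \cite{HS} study the analogous question for maximization.

Sampling from nearly log-concave densities goes back to Applegate and Kannan \cite{AK}, and annealing for convex optimization to Kalai and Vempala \cite{KV}. We use the sampler of \cite{BLNR} as a subroutine. We do not prove that our outer Markov chain mixes. We show instead that a distribution whose free energy has nearly stopped decreasing must be nearly optimal. This way of analyzing a chain was developed for other problems by Liu et al.\ \cite{LMRRW}.

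Our lower bound follows the familiar plan of hiding a random set that every query meets in typical proportions \cite{FMV,SF}. Chakrabarty, Chen and Khanna \cite{CCK} used about $n^{1/3}$ hidden blocks to bound the parallel complexity of exact minimization. We use a similar number of blocks, but ours are public, and the hidden set has a different density in each.

Hazan and Kale \cite{HK} introduced bandit submodular minimization and proved regret $\Oh(nT^{2/3})$. The best bound we know is $\Oh^*(n^{3/2}\sqrt T)$, obtained by running the convex bandit algorithm of Bakhtiari et al.\ \cite{BJLR} on the Lov\'asz extension. For a fixed function with noisy values, Ito \cite{Ito} proved an error bound $\Oh(n^{3/2}/\sqrt T)$ and a lower bound $\Omega(n/\sqrt T)$.

\section{Preliminaries}

We regard $x\in[0,1]^n$ as a list of arrival times. For any set function $g$, put
\[
S_t(x)=\{i:x_i\le t\},\qquad \hat g(x)=\int_0^1 g(S_t(x))\,dt .
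\]
This is the Lov\'asz extension of $g$ at $\mathbf 1-x$. It costs $n+1$ evaluations of $g$, and it is convex when $g$ is submodular \cite{Lov}. Replacing $x$ by $\mathbf 1-x$ and $g$ by $g(V\setminus\cdot)$ preserves both $\hat g(x)$ and submodularity. We call this operation \emph{reflection}.

Beyond convexity, we use the fact that $\hat g$ is separable in any group of coordinates whose order is held fixed.

\begin{lemma}\label{lem:sep}
Let $U=\{i_1,\dots,i_u\}$ and $U_a=\{i_1,\dots,i_a\}$. Fix the coordinates of $x$ outside $U$, and define
\[
B_t=S_t(x)\setminus U,\qquad d^g_a(t)=g(U_a\cup B_t)-g(U_{a-1}\cup B_t).
\]
If the numbers $y_a=x_{i_a}$ satisfy $y_1\le\dots\le y_u$, then
\begin{equation}\label{eq:sep}
\hat g(x)=\int_0^1g(B_t)\,dt+\sum_{a=1}^u\int_{y_a}^1d^g_a(t)\,dt .
\end{equation}
If $g$ is submodular, each $d_a^g$ is nonincreasing.
\end{lemma}

We also quote two results. Theorem numbers refer to the arXiv version of \cite{BLNR}.

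\begin{lemma}[\cite{BLNR}, Theorem 6 and the proof of Corollary 1]\label{lem:sampler}
Let $H:[0,1]^n\to\R$ be uniformly within an absolute constant of a convex $\Lambda$-Lipschitz function, where $\Lambda\ge1$, and let $\gamma\in(0,1/2)$. Annealed Hit-and-Run produces a point whose law is within total variation distance $\gamma$ of the density proportional to $e^{-H}$. It uses $\Oh^*(n^{4.5})$ evaluations of $H$ and $\mathrm{poly}(n,\log(\Lambda/\gamma))$ arithmetic operations.
\end{lemma}

\begin{lemma}[\cite{KV}; \cite{BLNR}, Theorem 7]\label{lem:KV}
If $H$ is convex on a convex body in $\R^u$ and $Y$ has density proportional to $e^{-H}$ on that body, then $\E H(Y)-\min H\le u+1$.
\end{lemma}

\section{Resampling a Window via Hit-and-Run}\label{sec:window}

\subsection{The window move}

Fix an integer $K\ge1$. For $k=0,\dots,K$, define the window
\[
I_k=\Big[\frac{k-1}K,\frac{k+1}K\Big]\cap[0,1].
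\]

\begin{center}\fbox{\parbox{0.92\textwidth}{
\textbf{Algorithm 1: Window move}\\
\textbf{Input:} a point $x\in[0,1]^n$, an index $k$, an inverse temperature $\beta$.\\
1. Let $W=\{i:x_i\in I_k\}$.\\
2. Keep the other coordinates, and redraw $x_W\in I_k^W$ with density proportional to $e^{-\beta\hat F(x)}$.
}}\end{center}

The move does not change $S_t(x)$ for $t\notin I_k$. Up to an additive constant, its potential is therefore $\beta\int_{I_k}F(S_t(x))\,dt$. By \eqref{eq:model}, this is within
\begin{equation}\label{eq:local}
2\beta\rho/K
\end{equation}
of the convex function $x_W\mapsto\beta\int_{I_k}f(S_t(x))\,dt$. So Lemma~\ref{lem:sampler} implements the move for every $\beta\le K/\rho$.

\subsection{Decrease of the free energy}

For a bounded probability density $\mu$ on $[0,1]^n$, define the energy and the free energy by
\[
\mathcal E(\mu)=\E_\mu\hat F-\min F,\qquad
\Phi_\beta(\mu)=\beta\,\mathcal E(\mu)+\int\mu\log\mu .
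\]
Both are nonnegative. Let $P_k\mu$ be the law obtained by applying Algorithm 1 to a sample from $\mu$, and let $P\mu$ be the average of $P_0\mu,\dots,P_K\mu$. The next theorem is the main step of the analysis.

\begin{theorem}[Descent]\label{thm:descent}
Let $\alpha=1/(16K^2(K+1))$. For every $\beta>0$ and every $\mu$,
\[
\Phi_\beta(P\mu)\le\Phi_\beta(\mu)-\alpha\big[\beta\,\mathcal E(\mu)-66K^2\beta\rho-2n\big].
\]
\end{theorem}

The proof compares the window move with a map that makes the elements of a minimizer arrive slightly earlier inside the window. By Lemma~\ref{lem:sep}, the energy gains of these maps add up over the windows. Their entropy costs are individually large, but the large first-order parts cancel in the sum.

\section{Minimization via Simulated Annealing}\label{sec:anneal}

Let $L\in[1,n]$ be the amount of non-convexity that we allow in one window. The polynomial-time algorithm uses $L=1$. With $\alpha$ as in Theorem~\ref{thm:descent}, set
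\[
K=\lceil(n/L)^{1/3}\rceil,\qquad
\beta_j=\min\Big\{\frac{KL}\rho,\ \frac{(1+\alpha/2)^j}M\Big\},\qquad
N=\Big\lceil\frac4\alpha\log\frac{2KLM}\rho\Big\rceil .
\]

\begin{center}\fbox{\parbox{0.92\textwidth}{
\textbf{Algorithm 2: Windowed annealing}\\
1. Draw $X_0$ uniformly from $[0,1]^n$.\\
2. For $j=0,\dots,2N-1$, draw $k$ uniformly from $\{0,\dots,K\}$, and obtain $X_{j+1}$ by applying Algorithm 1 to $(X_j,k,\beta_j)$.\\
3. Among all the sets $S_t(X_j)$, return a set $\widehat S$ with the least value of $F$.
}}\end{center}

\begin{theorem}\label{thm:anneal}
If the window moves are sampled exactly, then $\E F(\widehat S)-\min F\le352K(K+1)\rho$.
\end{theorem}

Combining this with the sampler gives the upper bound.

\begin{corollary}\label{cor:main}
Under \eqref{eq:model}, there is a randomized algorithm that, with probability at least $3/4$, returns a set with
\[
f(\widehat S)-\min f\le Cn^{2/3}\rho .
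\]
It uses $\Oh^*(n^{6.5})$ evaluations of $F$ and $\mathrm{poly}(n,\log(2M/\rho))$ arithmetic operations.
\end{corollary}

Keeping the best output of $r$ independent runs reduces the failure probability to $4^{-r}$. We have not tried to optimize the number of queries.

\section{A Matching Lower Bound}\label{sec:lower}

\begin{theorem}\label{thm:lower}
Let $n$ be sufficiently large, let $\rho>0$, and let $n\le Q\le\exp(cn/\log^2n)$. For every randomized algorithm that makes at most $Q$ queries, there are a submodular $f$ and a function $F$ satisfying \eqref{eq:model}, with $M\le Cn\rho$, such that with probability at least $3/4$,
\[
f(\widehat S)-\min f\ \ge\ \frac{c\,\rho}{(\log n)^{1/3}}\Big(\frac n{\log Q}\Big)^{2/3}.
\]
\end{theorem}

\begin{remark}[Larger Query Budgets]
For general $L$, the sampler of \cite{AK} implements a window move with $e^{\Oh(L)}\mathrm{poly}(n,M/\rho)$ queries. Theorem~\ref{thm:anneal} then gives error $\Oh(\rho(n/L)^{2/3})$. Hence, when $M/\rho$ is polynomial and $Q$ exceeds a large enough polynomial, Theorem~\ref{thm:lower} is tight up to the factor $(\log n)^{1/3}$.
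\end{remark}

\subsection{The construction}

Take disjoint blocks $V_1,\dots,V_K\subseteq V$ of size $m$, where $3K$ divides $m$. Elements outside the blocks play no role. Let $q_\ell=(2K-\ell)/(3K)\in[1/3,2/3]$. The hidden set $U$ consists of a uniformly random subset of size $q_\ell m$ from each $V_\ell$, chosen independently. For $S\subseteq V$, define
\[
x_\ell=\frac{|S\cap V_\ell|}m,\qquad
y_\ell=\frac{|S\cap U\cap V_\ell|}m-q_\ell x_\ell,\qquad
h_\ell=\frac{|(U\cap V_\ell)\setminus S|}m,\qquad
G_\ell=\prod_{i<\ell}(1-h_i).
\]
Set
\[
\tau=\frac1{162K(1+\log n)},\qquad \eta=\frac\tau{100}.
\]
Let $\psi$ be the odd function whose derivative equals $1$ on $[0,\tau]$, falls linearly to $0$ on $[\tau,2\tau]$, and vanishes afterwards. Put $r(y)=|y-\psi(y)|$ and $s(y)=\max\{y,\psi(y)\}$. The hidden function is
\begin{align}
f_U(S)={}&\sum_{i<\ell}\frac1{q_i-q_\ell}\left[(1-x_i)x_\ell-\frac{y_iy_\ell-\psi(y_i)\psi(y_\ell)}{q_i(1-q_\ell)}\right]\label{eq:pair}\\
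&+\frac1\tau\sum_\ell\left[x_\ell(1-x_\ell)-\frac{(y_\ell-\eta)_+^2}{q_\ell(1-q_\ell)}\right]\label{eq:diag}\\
&+\sum_\ell\Big[\tfrac12r(y_\ell)-y_\ell+(1-G_\ell)s(y_\ell)\Big].\label{eq:gate}
\end{align}
It will be confused with the following nonnegative function, which does not depend on $U$:
\[
f_0(S)=\sum_{i<\ell}\frac{(1-x_i)x_\ell}{q_i-q_\ell}+\frac1\tau\sum_\ell x_\ell(1-x_\ell).
\]

Line \eqref{eq:gate} rewards correlation with $U$ in every block. The gate $G_\ell$ switches off the reward in block $\ell$ when $S$ misses much of $U$ in earlier blocks. As a result, a query sees fluctuations of the size of one block, while $U$ collects the reward from all $K$ blocks. Lines \eqref{eq:pair} and \eqref{eq:diag} restore submodularity at little cost at $U$.

\subsection{Properties of the hidden function}

\begin{lemma}\label{lem:submod}
For every $U$, the function $f_U$ is submodular and $f_U(U)\le-K/12$.
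\end{lemma}

\begin{lemma}\label{lem:hide}
For every fixed $S$,
\[
\Prob_U\big(|f_U(S)-f_0(S)|>\eta\big)\le2(K+1)e^{-m\eta^2/2}.
\]
\end{lemma}

Up to logarithms, Lemma~\ref{lem:hide} requires $m\approx\eta^{-2}\approx K^2$, so that $n\approx K^3$. The ratio of the gap to the error is then $K/\eta\approx n^{2/3}$.

\section{Stochastic and Bandit Submodular Minimization}\label{sec:bandit}

Let $f_1,\dots,f_T:2^V\to[0,1]$ be submodular functions fixed in advance. In round $j$ the learner chooses a set $A_j$. It observes a number in $[0,1]$ whose conditional mean is $f_j(A_j)$. This covers both exact and noisy feedback. The regret is
\[
R_T=\max_{U\subseteq V}\ \E\sum_{j=1}^T\big(f_j(A_j)-f_j(U)\big).
\]

Given a submodular $f$, let $\pi_{f,\beta}$ be the law of $S_t(x)$, where $x$ has density proportional to $e^{-\beta\hat f}$ on $[0,1]^n$ and $t$ is independent and uniform on $[0,1]$. The next theorem says that this law nearly minimizes any submodular $g$ that is close to $f$ on its samples.

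\begin{theorem}\label{thm:explore}
For all submodular $f,g:2^V\to[0,1]$ and all $\beta\ge1$, a set $S\sim\pi_{f,\beta}$ satisfies
\[
\E g(S)-\min g\le\frac{3n}\beta+C\beta\sqrt n\,\log(2\beta n)\ \E\big(g(S)-f(S)\big)^2 .
\]
\end{theorem}

The information-theoretic argument of Russo and Van Roy \cite{RVR}, in the minimax form of Bubeck et al.\ \cite{BDKP}, turns this into a regret bound.

\begin{corollary}\label{cor:bandit}
Some strategy has $R_T\le Cn^{5/4}\sqrt{T\log(2nT)}$ for every sequence $f_1,\dots,f_T$. In particular, $T$ noisy evaluations of a fixed $f$ suffice to find $\widehat S$ with
\[
\E f(\widehat S)-\min f\le Cn^{5/4}\sqrt{\log(2nT)/T}.
\]
\end{corollary}

The exponent $5/4$ is smaller than the exponent $4/3$ in the lower bound of Rajaraman and Han \cite{RH} for general convex bandits. Unlike the methods of \cite{BJLR,Ito}, our strategy is not computationally efficient. The optimal exponent for these two problems lies in $[1,5/4]$, and we leave it open.

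\appendix

\section{Proofs of Sections 3 and 4}

\begin{proof}[Proof of Lemma~\ref{lem:sep}]
If exactly $a$ of the numbers $y_1,\dots,y_u$ are at most $t$, then $S_t(x)=U_a\cup B_t$. Telescoping gives
\[
g(S_t(x))=g(B_t)+\sum_a\mathbf 1\{y_a\le t\}\,d_a^g(t),
\]
and integration gives \eqref{eq:sep}. The sets $B_t$ increase with $t$, so the marginal values $d_a^g(t)$ of a submodular function do not increase.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:descent}]
Let $U$ minimize $f$, and put $\delta=1/(8K^2)$. Define $\chi_k(t)=(1-|Kt-k|)_+$ and $b_k(t)=t\chi_k(t)$. Almost everywhere on $[0,1]$,
\begin{equation}\label{eq:partition}
\sum_k\chi_k=1,\qquad\sum_kb_k'=1,\qquad|b_k'|\le2K,\qquad\sum_k(b_k')^2\le8K^2 .
\end{equation}
Let $\Theta_k$ be the map that replaces $x_i$ by $x_i-\delta b_k(x_i)$ for $i\in U$ and keeps the other coordinates. Since $\delta|b_k'|\le1/4$, the function $t-\delta b_k(t)$ is strictly increasing. It maps $I_k$ into $I_k$ and fixes every point outside $I_k$. In particular, $\Theta_k$ is injective and preserves the order of the coordinates in $U$.

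\medskip\noindent
Step 1. (Comparison) Both $P_k$ and $\Theta_k$ preserve the pair $(W,x_{V\setminus W})$ of Algorithm 1. Among laws with a given distribution of this pair, $\Phi_\beta$ is minimized by the law whose conditional densities are proportional to $e^{-\beta\hat F}$. This is the Gibbs variational principle, applied conditionally. Hence
\begin{equation}\label{eq:compare}
\Phi_\beta(P_k\mu)\le\Phi_\beta(\Theta_k\mu),
\end{equation}
where $\Theta_k\mu$ is the image of $\mu$.

\medskip\noindent
Step 2. (Entropy) By a change of variables, passing from $\mu$ to $\Theta_k\mu$ increases $\int\mu\log\mu$ by
\[
-\E_\mu\sum_{i\in U}\log\big(1-\delta b_k'(x_i)\big).
\]
We have $-\log(1-z)\le z+z^2$ for $|z|\le1/2$. By \eqref{eq:partition}, the sum of these increases over $k$ is at most $|U|(\delta+8K^2\delta^2)=2\delta|U|$.

\medskip\noindent
Step 3. (Energy) Fix $x$, list $U$ in order of arrival, and apply Lemma~\ref{lem:sep} to $x$ and $\Theta_kx$. Since $d_a^f$ is nonincreasing,
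\[
\hat f(\Theta_kx)-\hat f(x)=\sum_a\int_{(1-\delta\chi_k(y_a))y_a}^{y_a}d_a^f(t)\,dt\le\delta\sum_a\chi_k(y_a)\int_0^{y_a}d_a^f(t)\,dt .
\]
Sum over $k$, and use \eqref{eq:sep} once more with all $y_a=0$. This gives
\[
\sum_k\big[\hat f(\Theta_kx)-\hat f(x)\big]\le\delta\int_0^1\big[f(S_t(x)\cup U)-f(S_t(x))\big]dt .
\]
The level sets of $x$ and $\Theta_kx$ agree for $t\notin I_k$. So replacing $\hat f$ by $\hat F$ changes the left side by at most $2\rho\sum_k|I_k|=4\rho$.

\medskip\noindent
Step 4. (Conclusion) Let $S=S_t(x)$ with $x\sim\mu$ and $t$ uniform, and put $\Delta=\sum_k[\Phi_\beta(P_k\mu)-\Phi_\beta(\mu)]$. Steps 1--3 give
\[
\Delta\le\beta\delta\,\E[f(S\cup U)-f(S)]+4\beta\rho+2\delta|U| .
\]
Reflection permutes the windows and replaces $U$ by its complement. Therefore also
\[
\Delta\le\beta\delta\,\E[f(S\cap U)-f(S)]+4\beta\rho+2\delta(n-|U|).
\]
Adding the two bounds and using submodularity,
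\[
2\Delta\le-\beta\delta\big(\E f(S)-f(U)\big)+8\beta\rho+2\delta n .
\]
Now $\E f(S)-f(U)\ge\mathcal E(\mu)-2\rho$ and $8=64K^2\delta$. Thus
\[
2\Delta\le-\delta\big[\beta\mathcal E(\mu)-66K^2\beta\rho-2n\big].
\]
Finally, $\Phi_\beta$ is convex, so $\Phi_\beta(P\mu)-\Phi_\beta(\mu)\le\Delta/(K+1)$. The theorem follows because $\alpha=\delta/(2(K+1))$.
\end{proof}

\section{Proofs of Section 5}

\begin{proof}[Proof of Theorem~\ref{thm:anneal}]
Let $\mu_j$ be the density of $X_j$, and write $\mathcal E_j=\mathcal E(\mu_j)$. Put $\beta_{-1}=\beta_0=1/M$ and $\Psi_j=\Phi_{\beta_{j-1}}(\mu_j)$. Then $\Psi_0\le1$, and $\Psi_j\ge0$ for all $j$.

Since $\beta_j\rho\le KL$ and $n\le K^3L$, we have $\alpha(66K^2\beta_j\rho+2n)\le5L$. Also $\beta_j-\beta_{j-1}\le\alpha\beta_j/2$. Theorem~\ref{thm:descent} therefore gives
\[
\Psi_{j+1}\le\Psi_j+(\beta_j-\beta_{j-1})\mathcal E_j-\alpha\beta_j\mathcal E_j+5L\le\Psi_j-\frac\alpha2\beta_j\mathcal E_j+5L .
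\]
The choice of $N$ ensures that $\beta_j=KL/\rho$ for $j\ge N$. Summing over $0\le j<2N$,
\[
\frac{\alpha KL}{2\rho}\sum_{j=N}^{2N-1}\mathcal E_j\le10NL+1\le11NL .
\]
So some $j$ has $\mathcal E_j\le22\rho/(\alpha K)=352K(K+1)\rho$. It remains to note that $F(\widehat S)\le\hat F(X_j)$ for every $j$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Take $L=1$. With exact moves, Theorem~\ref{thm:anneal} and Markov's inequality give $F(\widehat S)-\min F\le3520K(K+1)\rho$ with probability at least $9/10$. Passing from $F$ to $f$ costs at most $2\rho$.

To implement a move, rescale $I_k^W$ to a unit cube and add unused coordinates to reach dimension $n$. By \eqref{eq:local}, the potential is within $2$ of a convex function. That function has Lipschitz constant at most $n\beta_j(M+2\rho)\le3nKM/\rho$. Apply Lemma~\ref{lem:sampler} with $\gamma=1/(20N)$. The implemented run can then be coupled with the exact run so that they agree with probability at least $9/10$.

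There are $2N=\Oh^*(n)$ moves. Each evaluates $\hat F$ at $\Oh^*(n^{4.5})$ points, and each such evaluation costs $n+1$ queries.
\end{proof}

\section{Proofs of Section 6}

We use the following facts, which are immediate from the definitions. The functions $\psi,r,s$ have Lipschitz derivatives, and
\[
|\psi|\le\tfrac32\tau,\quad 0\le\psi',s'\le1,\quad r''=|\psi''|\le\tfrac1\tau,\quad 0\le s''\le\tfrac1\tau,\quad s\ge-\tfrac32\tau,\quad r(y)\le|y| .
\]
On $[-\tau,\tau]$ we have $\psi(y)=s(y)=y$ and $r(y)=0$. Also $q_i(1-q_\ell)\ge1/9$. For each $\ell$, the sum of $1/|q_i-q_\ell|$ over $i<\ell$ is at most $3K(1+\log n)=1/(54\tau)$, and so is the sum over $i>\ell$.

\begin{proof}[Proof of Lemma~\ref{lem:submod}]
For distinct $e,e'\notin S$, we must show that
\[
D=m^2\big[f_U(S+e+e')-f_U(S+e)-f_U(S+e')+f_U(S)\big]\le0 .
\]
For $e\in V_\ell$, put $u_e=\mathbf 1_U(e)-q_\ell$. Adding $e$ increases $x_\ell$ by $1/m$, increases $y_\ell$ by $u_e/m$, and increases $1-h_\ell$ by $\mathbf 1_U(e)/m$.

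\medskip\noindent
Case 1. (Same block) Let $e,e'\in V_\ell$, and hold the other blocks fixed. Lines \eqref{eq:pair} and \eqref{eq:gate} together equal an affine function of $(x_\ell,y_\ell,h_\ell)$ plus
\[
\varphi(y_\ell)=\kappa\,\psi(y_\ell)+\tfrac12r(y_\ell)+(1-G_\ell)s(y_\ell),
\qquad\text{where}\quad|\kappa|\le\frac2{54\tau}\cdot9\cdot\frac{3\tau}2=\frac12 .
\]
Hence $0\le\varphi''\le2/\tau$. Including line \eqref{eq:diag}, there are $\theta,\theta'\in[0,1]$ with
\[
D=\frac2\tau\left[\theta\,u_eu_{e'}-1-\theta'\frac{u_eu_{e'}}{q_\ell(1-q_\ell)}\right].
\]
If both or neither of $e,e'$ lie in $U$, then $0<u_eu_{e'}<1$. Otherwise $u_eu_{e'}=-q_\ell(1-q_\ell)$. In either case $D\le0$.

\medskip\noindent
Case 2. (Different blocks) Let $e\in V_i$ and $e'\in V_\ell$ with $i<\ell$. Line \eqref{eq:diag} contributes nothing. In line \eqref{eq:pair} only the term $(i,\ell)$ contributes. Since $0\le\psi'\le1$, its contribution is
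\[
D_1=-\frac1{q_i-q_\ell}\left[1+\theta\frac{u_eu_{e'}}{q_i(1-q_\ell)}\right]\qquad\text{for some }\theta\in[0,1].
\]
The contribution $D_2$ of line \eqref{eq:gate} comes from the terms $-G_js(y_j)$ with $j\ge\ell$.
\begin{itemize}
\item Suppose $e\notin U$. Then $D_2=0$. Also $u_eu_{e'}\ge-q_i(1-q_\ell)$, so $D_1\le0$.
\item Suppose $e,e'\in U$. The term $j=\ell$ contributes at most $0$, since $s$ is nondecreasing. Each term $j>\ell$ contributes at most $3\tau/2$. So $D_2\le3K\tau/2\le1$, while $D_1\le-1$.
\item Suppose $e\in U$ and $e'\notin U$. Only $j=\ell$ contributes, and $D_2\le q_\ell\le1$. Here $u_eu_{e'}=-(1-q_i)q_\ell$, so
\[
D_1\le-\frac1{q_i-q_\ell}\cdot\frac{q_i(1-q_\ell)-(1-q_i)q_\ell}{q_i(1-q_\ell)}=-\frac1{q_i(1-q_\ell)}\le-1 .
\]
\end{itemize}
This proves submodularity.

\medskip
At $S=U$ we have $x_\ell=q_\ell$, $y_\ell=q_\ell(1-q_\ell)\ge2/9$ and $G_\ell=1$. In line \eqref{eq:pair}, everything cancels except the products of $\psi$, which sum to at most
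\[
K\cdot\frac1{54\tau}\cdot9\cdot\frac{9\tau^2}4=\frac{3K\tau}8\le\frac K{432}.
\]
Line \eqref{eq:diag} is at most $2K\eta/\tau=K/50$. Line \eqref{eq:gate} is at most $-\sum_\ell y_\ell/2\le-K/9$. The total is at most $-K/12$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hide}]
Since $U$ has exactly $q_\ell m$ elements in $V_\ell$, we have $y_\ell=-m^{-1}\sum_{e\in V_\ell\setminus S}(\mathbf 1_U(e)-q_\ell)$. Hoeffding's bound for sampling without replacement \cite{Hoe} gives
\begin{equation}\label{eq:mgf}
\E e^{\lambda y_\ell}\le\exp\big(\lambda^2(1-x_\ell)/(8m)\big)\qquad\text{for all }\lambda\in\R .
\end{equation}
Let $\mathcal T$ be the event that $|y_\ell|\le\eta$ for all $\ell$. It fails with probability at most $2Ke^{-2m\eta^2}$. On $\mathcal T$,
\[
f_U(S)-f_0(S)=-Z,\qquad\text{where }Z=\sum_\ell G_\ell y_\ell .
\]
Put $v=\sum_\ell G_\ell^2(1-x_\ell)$. The blocks are independent and $G_\ell$ depends only on earlier blocks. So \eqref{eq:mgf} implies $\E\exp(\lambda Z-\lambda^2v/(8m))\le1$.

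We have $1-x_\ell=(h_\ell+y_\ell)/q_\ell$, and $\sum_\ell G_\ell h_\ell\le1$ by telescoping. Therefore $v\le3(1+K\eta)\le4$ on $\mathcal T$. Markov's inequality with $\lambda=\pm m\eta$ now gives
\[
\Prob\big(\mathcal T\cap\{|Z|>\eta\}\big)\le2e^{-m\eta^2/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $L=\log(16n(Q+1))$, so that $L=\Theta(\log Q)$. For a small absolute constant $c_1$, let
\[
K=\left\lfloor c_1\Big(\frac n{L(1+\log n)^2}\Big)^{1/3}\right\rfloor .
\]
The upper bound on $Q$ ensures $K\ge1$. Let $m$ be the largest multiple of $3K$ with $Km\le n$. Then $m\ge n/(2K)$, and $m\eta^2\ge2L$ if $c_1$ is small enough. After rescaling all functions, we may assume $\rho=\eta$.

Define $F_U(S)=f_0(S)$ if $|f_U(S)-f_0(S)|\le\eta$, and $F_U(S)=f_U(S)$ otherwise. The pair $(f_U,F_U)$ satisfies \eqref{eq:model}. Moreover, $|F_U|\le CK/\tau\le Cn\eta$, so one value of $M$ serves for every $U$.

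Fix the random seed of the algorithm and run it on $f_0$. Its queries and its output form a list of at most $Q+1$ sets that does not depend on $U$. By Lemma~\ref{lem:hide}, we have $|f_U-f_0|\le\eta$ on the whole list, except with probability $2(K+1)(Q+1)e^{-L}\le1/4$. In that case the run on $F_U$ is the same, and its output has $f_U(\widehat S)\ge-\eta$. Lemma~\ref{lem:submod} then gives
\[
\frac{f_U(\widehat S)-\min f_U}\eta\ge\frac K{12\eta}-1\ge K^2(1+\log n)\ge\frac c{(\log n)^{1/3}}\Big(\frac n{\log Q}\Big)^{2/3}.
\]
Averaging over the seed shows that some fixed $U$ has this property with probability at least $3/4$.
\end{proof}

\section{Proofs of Section 7}

\begin{proof}[Proof of Theorem~\ref{thm:explore}]
Multiply $f$ and $g$ by $\beta$. They now take values in $[0,\beta]$, and $x$ has density proportional to $e^{-\hat f}$. Let $h=g-f$ and $\lambda=C_1\sqrt n\log(2\beta n)$, where $C_1$ is a large absolute constant. We prove that for every $U\subseteq V$,
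\begin{equation}\label{eq:half}
\E g(S\cup U)\ge\E g(S)-3|U|-10\lambda\,\E h(S)^2 .
\end{equation}
Reflection gives the same bound for $\E g(S\cap U)$, with $n-|U|$ in place of $|U|$. The theorem then follows from $g(U)\ge g(S\cup U)+g(S\cap U)-g(S)$, after undoing the scaling.

We may assume $u=|U|\ge1$. Condition on the coordinates outside $U$ and on the order of the coordinates in $U$. All expectations below are conditional. In the notation of Lemma~\ref{lem:sep}, the extensions become functions of $y$, and $y$ has density proportional to $e^{-\hat f(y)}$ on the simplex $0\le y_1\le\dots\le y_u\le1$. Note that $\hat g(0)=\E g(S\cup U)$. Define
\[
N(t)=\#\{a:y_a\le t\},\qquad p_a(t)=\Prob(N(t)=a),\qquad h_a(t)=h(U_a\cup B_t).
\]
With $\zeta=1/(5\beta)$, put
\[
D^2=\E h(S)^2=\int_0^1\sum_{a=0}^up_ah_a^2\,dt,\qquad
J=\int_0^{1-\zeta}t^2\sum_{a=0}^u\frac{(p_a')^2}{p_a}\,dt .
\]

\medskip\noindent
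Step 1. (A tangent bound) For a set function $k$, let
\[
\mathcal L^k(y)=\hat k(y)+\sum_ay_ad_a^k(y_a)=\int_0^1k(B_t)\,dt+\sum_aQ_a^k(y_a),
\qquad Q_a^k(t)=t\,d_a^k(t)+\int_t^1d_a^k .
\]
If $k$ is submodular, then $d_a^k$ is nonincreasing. It follows that $Q_a^k$ is nonincreasing and that $\mathcal L^k\le\hat k(0)$.

Let $y'$ be an independent copy of $y$, and let $z$ be their coordinatewise minimum, which also lies in the simplex. Then $Q_a^f(z_a)=\max\{Q_a^f(y_a),Q_a^f(y'_a)\}$. Hence
\begin{equation}\label{eq:tangent}
\hat g(0)\ge\E\mathcal L^g(z)=\E\mathcal L^f(y)+\Gamma+\E\mathcal L^h(z),
\qquad\Gamma=\frac12\sum_a\E\big|Q_a^f(y_a)-Q_a^f(y_a')\big| .
\end{equation}

\medskip\noindent
Step 2. (Integration by parts) Let $b(t)=t$ on $[0,1-\zeta]$, and extend $b$ linearly to $b(1)=0$. Put
\[
\sigma=\sum_a\big[b'(y_a)+b(y_a)d_a^f(y_a)\big],\qquad
X=\sum_a\big[1-b'(y_a)+(y_a-b(y_a))d_a^f(y_a)\big].
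\]
Since $|d_a^f|\le\beta$, we have $|\sigma|\le6\beta u$ and $X\ge4\beta\,\#\{a:y_a>1-\zeta\}$. The vector field $(b(y_a))_a$ is tangent to every face of the simplex. So for Lipschitz $w$,
\begin{equation}\label{eq:ibp}
\E[w\sigma]=-\E\sum_ab(y_a)\,\partial_aw .
\end{equation}
In particular $\E\sigma=0$. The identity $\sigma=\mathcal L^f(y)-\hat f(y)+u-X$ now has two consequences:
\begin{equation}\label{eq:score}
\E\mathcal L^f(y)=\E\hat f(y)-u+\E X,\qquad
\E|\sigma|\le\E|\sigma(y)-\sigma(y')|\le2\Gamma+4u+2\E X .
\end{equation}
For the last inequality we used Lemma~\ref{lem:KV}, which gives $\E|\hat f(y)-\hat f(y')|\le2(u+1)\le4u$.

\medskip\noindent
Step 3. (The error term) The number of coordinates of $z$ that are at most $t$ is the maximum of two copies of $N(t)$. Its law is $\tilde p_a=p_a(\Pi_a+\Pi_{a-1})$, where $\Pi_a=p_0+\dots+p_a$ and $\Pi_{-1}=0$. Since $\sum_ip_i'=0$, we have $|\Pi_a'|\le\frac12\sum_i|p_i'|$. Therefore
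\[
|\tilde p_a-p_a|\le p_a,\qquad|\tilde p_a'|\le2|p_a'|+p_a\Big(\sum_i(p_i')^2/p_i\Big)^{1/2}.
\]
The first bound gives $\E\hat h(z)\ge\E\hat h(y)-D$. The density of $z_a$ is $\sum_{i\ge a}\tilde p_i'$. So summation by parts, the second bound and Cauchy--Schwarz give
\[
\sum_a\E\big[z_ad_a^h(z_a);\,z_a\le1-\zeta\big]=\int_0^{1-\zeta}t\sum_ah_a\tilde p_a'\,dt\ge-3D\sqrt J .
\]
The terms with $z_a>1-\zeta$ sum to at least $-X/2$, because $|d_a^h|\le2\beta$ and $z_a\le y_a$. Combining these estimates with \eqref{eq:tangent} and \eqref{eq:score},
\begin{equation}\label{eq:almost}
\hat g(0)\ge\E\hat g(y)-u+\Gamma+\tfrac12\E X-D-3D\sqrt J .
\end{equation}

\medskip\noindent
Step 4. (Bounding $J$) By \eqref{eq:sep}, the density of $y$ on the simplex is a product of positive continuous functions of single coordinates. Thus $p_a(t)$ is a constant multiple of $Z_a^-(t)Z_a^+(t)$. Here $Z_a^-(t)$ integrates the first $a$ factors over $0\le y_1\le\dots\le y_a\le t$, and $Z_a^+(t)$ integrates the others over $t\le y_{a+1}\le\dots\le y_u\le1$. Put
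\[
r_a^-=(\log Z_a^-)',\qquad r_a^+=-(\log Z_a^+)',\qquad\omega(t)=t\,\mathbf 1\{t\le1-\zeta\}.
\]
Then $p_a'/p_a=r_a^--r_a^+$. The functions $\omega r_a^\pm$ are bounded, because $Z_a^-$ and $Z_a^+$ vanish to finite order at $0$ and $1$, respectively, and are positive elsewhere. Hence
\[
w(y)=\int_0^1\omega(t)\big(r^-_{N(t)}(t)-r^+_{N(t)}(t)\big)dt
\]
is Lipschitz. Its partial derivative $\partial_aw$ equals $\omega\cdot(p_{a-1}'/p_{a-1}-p_a'/p_a)$, evaluated at $y_a$. The density of $y_a$ is $\sum_{i\ge a}p_i'$. So \eqref{eq:ibp} and summation by parts give $\E[w\sigma]=J$.

To bound $w$, we write it as a difference of a backward and a forward martingale, in the manner of Lyons and Zheng \cite{LZ}. With $y_0=0$ and $y_{u+1}=1$, we have $w=\sum_{a=1}^u\xi_a^--\sum_{a=1}^u\xi_a^+$, where
\[
\xi_a^+=\int_{y_{a-1}}^{y_a}\omega\,r^+_{a-1}\,dt-\omega(y_a),\qquad
\xi_a^-=\int_{y_a}^{y_{a+1}}\omega\,r^-_a\,dt-\omega(y_a).
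\]
Given $y_1,\dots,y_{a-1}$, the variable $y_a$ has survival function $Z^+_{a-1}(t)/Z^+_{a-1}(y_{a-1})$, so its hazard rate is $r^+_{a-1}$. Consequently $\xi_a^+$ has conditional mean zero, and $\int_{y_{a-1}}^{y_a}r^+_{a-1}$ is conditionally a standard exponential variable. As $0\le\omega\le1$, this yields
\[
\E\big[e^{\theta\xi_a^+}\mid y_1,\dots,y_{a-1}\big]\le e^{C\theta^2}\qquad\text{for }|\theta|\le1/2 .
\]
The same holds for $\xi_a^-$ given $y_{a+1},\dots,y_u$. Iterating, and applying Cauchy--Schwarz to the two sums, we obtain $\E e^{|w|/(4\sqrt n)}\le C$. For large $C_1$, it follows that $6\beta u\,\E[|w|;|w|>\lambda]\le1$. By \eqref{eq:score},
\[
J\le\lambda\,\E|\sigma|+1\le4\lambda\big(\Gamma+\tfrac12\E X+u\big)+1 .
\]

\medskip\noindent
Step 5. (Conclusion) We have $3D\sqrt J\le J/(4\lambda)+9\lambda D^2$ and $D\le1/4+\lambda D^2$. Substituting into \eqref{eq:almost},
\[
\hat g(0)\ge\E\hat g(y)-2u-\tfrac12-10\lambda D^2 .
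\]
Averaging over the conditioning proves \eqref{eq:half}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bandit}]
The learner replaces each observation by a random bit $Y_j$ with that mean. Then $Y_j$ is conditionally Bernoulli with mean $f_j(A_j)$. There are finitely many deterministic strategies for such feedback. The expected regret of each is continuous in $(f_1,\dots,f_T,U)$, which ranges over a compact set. By the minimax theorem, it suffices to bound the Bayesian regret for an arbitrary finitely supported prior on $(f_1,\dots,f_T,U)$.

Condition on the history before round $j$. Let $\bar f$ be the conditional mean of $f_j$, and let $g_U$ be its conditional mean given $U$ as well. Both are submodular with values in $[0,1]$. Draw $A_j\sim\pi_{\bar f,\beta}$ with fresh randomness. The conditional regret in this round is $\E[g_U(A_j)-g_U(U)]$. By Pinsker's inequality,
\[
2\,\E\big(g_U(A_j)-\bar f(A_j)\big)^2
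\]
is at most the conditional mutual information between $U$ and $(A_j,Y_j)$. By the chain rule, the expectations of these informations sum to at most $\log2^n$. Theorem~\ref{thm:explore} therefore bounds the Bayesian regret by
\[
\frac{3nT}\beta+C\beta n^{3/2}\log(2\beta n).
\]
Choose $\beta^2=T/(\sqrt n\log(2nT))$. If this is less than $1$, the claim already follows from $R_T\le T$. For a fixed function $f$, return $A_j$ for a uniformly random $j$.
\end{proof}

\end{document}
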